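# Log plurigenera in stable families of arbitrary dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kollár proved that the sheaves $\omega_{X/S}^{[m]}(\lfloor m\Delta\rfloor)$ of a locally stable family over a reduced base, with coefficients $\ge\frac12$, are flat and commute with base change if the generic fibres are normal or the fibres are surfaces. We remove both restrictions. We also replace the bound $\frac12$ by a numerical condition that is necessary and sufficient for rational coefficients. Under the same condition, we show that the log plurigenera of stable families are deformation invariant. Finally, we prove Kollár's vanishing conjecture for these sheaves.

## 1. Introduction

### 1.1. Families

Fix real weights $a=(a_1,\dots,a_r)\in(0,1]^r$ and a Noetherian $\mathbb Q$-scheme $S$. A *locally stable family* $f:(X,\Delta=\sum a_iD_i)\to S$ is a flat morphism of finite type and pure relative dimension with the following properties.

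- There is an open subset $j:V\hookrightarrow X$, Gorenstein over $S$, whose complement has codimension $\ge2$ in every fibre. Each $D_i$ is an effective relative Cartier divisor on $V$, contained in the smooth locus of $f$.
- $K_{X/S}+\Delta$ is $\mathbb R$-Cartier, and every fibre is a semi-log canonical (slc) pair.

The family is *stable* if $f$ is projective and $K_{X/S}+\Delta$ is $f$-ample. These are the marked families of [K1, Paragraph 13]. The $D_i$ may be empty, reducible or non-reduced, and may share components. As in [K1], $\lfloor m\Delta\rfloor$ means $\sum\lfloor ma_i\rfloor D_i$, on the total space and on every fibre.

For $m\in\mathbb Z$ and $b\in\mathbb Z^r$ put
$$\mathcal F_{m,b}=\omega^{[m]}_{X/S}\Big(\sum b_iD_i\Big):=j_*\Big(\omega_{V/S}^{\otimes m}\Big(\sum b_iD_i\Big)\Big),\qquad \theta:=ma-b .$$
This sheaf *commutes with base change* if its pull-back under any base change is the corresponding sheaf of the new family.

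### 1.2. Previous results

Let $S$ be reduced. The sheaf $\mathcal F_{m,b}$ is flat and commutes with base change when $0\le\theta_i\le a_i$ for all $i$. This follows from the depth theorem of Alexeev and Kollár ([Ale08], [Kol13, 7.20]).

Beyond this range, Kollár treated $\omega^{[m]}_{X/S}(\lfloor m\Delta\rfloor-B)$, with $B\subset\lfloor\Delta\rfloor$ and all $a_i\ge\frac12$, in two cases:

- the generic fibres are normal [K1, Theorems 1 and 6];
- the relative dimension is 2 [K2, Theorem 1].

He posed the non-normal case in higher dimension as the main open question of [K1, Question 8].

For stable families, invariance of $h^0(\omega^{[m]}(\lfloor m\Delta\rfloor))$ has been deduced from the vanishing of higher cohomology. This works if $m\ge2$ and $m\Delta$ is integral [Fuj14]. In Kollár's two cases it also works for $m\gg1$, and for all $m\ge2$ if the weights lie in $\{\frac12,\frac23,\frac34,\dots,1\}$ ([K1, Corollary 3], [K2, Corollary 2]). For other weights the vanishing can fail, and Kollár asked whether the invariance still holds [K1, after Corollary 3]. The invariance theorems of [HMX13] and [HL26] concern log smooth families.

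### 1.3. New results

Write $\mathbb N=\{0,1,2,\dots\}$ and consider the condition
$$n\in\mathbb N^r,\quad n\cdot a\le1\quad\Longrightarrow\quad 0\le n\cdot\theta\le1. \tag{$*$}$$

**Theorem 1.** *Assume $(*)$. Let $f:(X,\Delta)\to S$ be a locally stable family with weights $a$, of any relative dimension, over a reduced base.*

1. *$\mathcal F_{m,b}$ is flat over $S$ and commutes with base change.*
2. *If $f$ is stable and $m\ge1$, then $f_*\mathcal F_{m,b}$ is locally free and commutes with base change.*

*Conversely, if $a$ is rational and $(*)$ fails, then (1) fails for some locally stable family with weights $a$ over a smooth curve.*

**Corollary 2.** *Let $f$ be locally stable over a reduced base, with all $a_i\ge\frac12$. Let $B$ be the sum of some of the $D_i$ of weight 1. Then $\omega^{[m]}_{X/S}(\lfloor m\Delta\rfloor-B)$ is flat and commutes with base change for every $m\in\mathbb Z$. If $f$ is stable, its direct image is locally free and commutes with base change for every $m\ge1$.*

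*Proof.* Here all $\theta_i\in[0,1]$, and $\theta_i\le\frac12$ when $a_i=\frac12$. If $n\cdot a\le1$, then either $\sum n_i\le1$, or $\sum n_i=2$ and only weights $\frac12$ occur. So $(*)$ holds. ∎

The first assertion of Corollary 2 contains the main theorems of [K1] and [K2]. The second answers Kollár's question on plurigenera, and is new even for surfaces with normal generic fibre. Theorem 1 also applies to small weights. For a single weight, $(*)$ says $0\le\theta\le1/\lfloor1/a\rfloor$.

The same construction proves the vanishing conjecture of [K2, Section 5], which is established there for normal varieties and for surfaces.

**Theorem 3.** *Let $(X,\Delta)$ be a projective slc pair in characteristic 0. Let $D$ be a $\mathbb Z$-divisor with no component in $\operatorname{Sing}X$, and let $0\le\Theta\le\Delta$. If $D+\Theta-(K_X+\Delta)$ is $\mathbb R$-Cartier and ample, then $H^i(X,\mathcal O_X(D))=0$ for $i>0$.*

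*In particular, $H^i(X,\omega_X^{[m]}(\lfloor m\Delta\rfloor))=0$ for $i>0$ if $K_X+\Delta$ is ample, $m\ge2$, and the coefficients of $\Delta$ lie in $\{\frac12,\frac23,\frac34,\dots\}\cup[1-\frac1m,1]$.*

### 1.4. Method

The proof in [K1] uses small modifications, which need not exist for slc pairs. The proof in [K2] uses the classification of slc surfaces. We use neither.

We fix a section $s$ on the special fibre and consider the pole orders along $\Delta$ with which powers of $s$ extend. They form a convex set. An extension theorem for roots (§3) shows that this set is stable under a rounding operation. A lattice argument (§4) then shows that any obstruction to extending $s$ is an integral linear inequality, of a kind that $(*)$ excludes.

Extending a section by means of a divisor built from sections is a classical idea; see Levine [Lev83] and Siu [Siu98]. Combining extension theorems with Diophantine approximation on a convex set of boundaries is inspired by [HM10], [Pău12] and [CL12]. The treatment of lc centres by torsion-freeness follows Ambro and Fujino.

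## 2. Conventions and quoted results

Except when discussing general bases, we work with quasi-projective schemes over $\mathbb C$. A *node* of a demi-normal scheme $X$ is a singular point of codimension one. Divisors are assumed to contain no nodes, and $D_P$ is the coefficient of a prime divisor $P$ in $D$.

The sections of $\mathcal O_X(D)$ are the rational functions $\varphi$ that are regular at the nodes and satisfy $\operatorname{ord}_P\varphi\ge-D_P$ for all $P$. They may vanish on whole components of $X$. Inequalities between vectors are coordinatewise.

We use the following results.

**(A) Depth** [Kol13, 7.20]. Let $(X,\Delta)$ be slc and $D$ a $\mathbb Q$-Cartier $\mathbb Z$-divisor. If $x$ is not the generic point of an lc centre, then $\operatorname{depth}_x\mathcal O_X(D)\ge\min\{3,\operatorname{codim}_Xx\}$.

**(B) Double cover** [Kol13, 5.23]. A demi-normal scheme has a demi-normal double cover, étale in codimension one, whose irreducible components are smooth in codimension one.

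**(C) Semi-resolution** [Kol08, Corollary 17]. Let $X$ be reduced and $D$ a Weil divisor. Let $U\subset X\setminus\operatorname{Supp}D$ be a dense open set with only smooth and double simple normal crossing (snc) points. There is a projective birational morphism $Y\to X$, an isomorphism over $U$, such that $\operatorname{Sing}Y$ maps birationally onto the closure of $\operatorname{Sing}U$. If $\Xi$ is the union of the preimage of $D$ and the exceptional set, then in suitable local coordinates on a smooth variety
$$Y=(x_1=0)\ \text{ or }\ (x_1x_2=0),\qquad \Xi=(y_1\cdots y_p=0)|_Y .$$

**(D) Ambro–Fujino theorem** ([Amb03], [Fuj16, Theorem 1.1]). Let $(Y,G)$ be an snc pair, possibly reducible, with $G$ a boundary. Let $h:Y\to Z$ be proper and $M$ a Cartier divisor.

1. If $M\sim_{\mathbb Q}K_Y+G$, every associated point of $R^ih_*\mathcal O_Y(M)$ is the generic point of the image of a stratum of $(Y,\lfloor G\rfloor)$.
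2. If $Z$ is projective and $M-K_Y-G$ is $\mathbb Q$-linearly equivalent to the pull-back of an ample $\mathbb Q$-divisor, then $H^i(Z,h_*\mathcal O_Y(M))=0$ for $i>0$.

**(E) Adjunction** [Kol23, §2.1 and Theorem 4.54]. If $f$ is locally stable over a smooth variety $S$ and $S_1\subset S$ is a smooth divisor, then $(X,f^*S_1+\Delta)$ is slc. If $(X,H+\Delta)$ is slc and $H$ is Cartier, then $H$ is demi-normal, both $X$ and $H$ are smooth at the generic points of $H\cap\operatorname{Supp}\Delta$, and $(H,\Delta|_H)$ is slc.

**(F) Valuative criterion** [K1, Proposition 16]. Over a reduced base, $\mathcal F_{m,b}$ is flat and commutes with base change provided the same holds for every family obtained by base change to the spectrum of a DVR.

We also use a standard fact: the boundaries supported on a fixed divisor that make $X$ an slc pair form a rational polytope. Indeed, being $\mathbb R$-Cartier is a rational affine condition, and the discrepancies on a fixed log resolution of the normalization are rational affine functions.

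**Construction 2.1.** Let $(X,\Delta)$ be slc, with $\Delta$ rational and the components of $X$ smooth in codimension one. Let $N$ be a $\mathbb Q$-Cartier divisor and $X^0\subset X$ a nonempty open set, not necessarily dense.

Blow up the closure of $X^0$ along the complement of $X^0$. Then apply (C), with $U\subset X^0$ containing all nodes of $X^0$. We obtain a projective morphism $\pi:Y\to X$ and an snc pair $(Y,\Xi)$ with these properties.

- $\pi$ is birational onto the closure of $X^0$. The nodes of $Y$ correspond to those of $X^0$, and $\pi$ is an isomorphism over them.
- $F:=\pi^{-1}(X\setminus X^0)$ is the support of a Cartier divisor.
- $\Xi$ contains $F$, the exceptional divisors, and the preimages of $\operatorname{Supp}\Delta$ and $\operatorname{Supp}N$.

Write $K_Y+\Delta_Y=\pi^*(K_X+\Delta)$. The coefficients of $\Delta_Y$ are at most 1. If a node of $X$ lies outside $X^0$, each of its branches in the closure of $X^0$ gives a component of $F$ with coefficient 1 in $\Delta_Y$. Put
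$$R:=\text{the sum of the prime divisors }E\not\subset F\text{ with }(\Delta_Y)_E=1 .$$

A $\mathbb Q$-Cartier divisor supported in $\Xi$ is locally of the form $\sum c_i(y_i=0)$: restriction to the double locus shows that the coefficients on the two branches agree. Hence round-downs of such divisors are Cartier, and so is $R$.

## 3. Lifting roots

**Setting 3.1.** Let $X\to Z$ be projective, with $Z$ affine. Let $t\in\mathcal O(Z)$ define a Cartier divisor $H=(t=0)$ on $X$, and assume that $(X,H+\Delta)$ is slc.

The sheaf $\omega_X$ is invertible at the generic points and nodes of $X$ and of $H$. Fix a canonical divisor $K$ whose support avoids these finitely many points. By (E), any divisor $D$ supported in $\operatorname{Supp}K\cup\operatorname{Supp}\Delta$ has a well-defined restriction $D|_H$.

We say that a rational function $s$ on $H$ *lifts to $D$* if $D$ is integral and $s=\sigma|_H$ for some $\sigma\in H^0(X,\mathcal O_X(D))$.

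**Proposition 3.2.** *In Setting 3.1, assume that $\Delta$ is rational. Let $q\ge1$ be an integer, and let $B$ be a $\mathbb Z$-divisor supported in $\operatorname{Supp}\Delta$ with $\Theta:=q\Delta-B\ge0$. Let*
$$s\in H^0\big(H,\mathcal O_H((qK+B)|_H)\big).$$
*Let $\Phi$ be a $\mathbb Q$-divisor and $B'$ a $\mathbb Z$-divisor such that $\Phi-\Delta$ and $B'-B$ are supported in $\operatorname{Supp}\Theta$, and*
$$B'\ge(q-1)\Phi .$$
*If $s^k$ lifts to $kq(K+\Phi)$ for some $k\ge1$, then $s$ lifts to $qK+B'$.*

*Proof.* The hypotheses pull back to the double cover (B), and a lift on the cover can be averaged over the covering involution. So we may assume that the components of $X$ are smooth in codimension one.

Put $D=qK+B$ and $N=q(K+\Delta)=D+\Theta$. Replacing $k$ by a multiple, assume that $kN$ is Cartier, and put $\mathcal N=\mathcal O_X(kN)$. Then $s^k$ is a section of $\mathcal N|_H$ that vanishes on $H\cap\operatorname{Supp}\Theta$. Its lift $\sigma$ is a rational section of $\mathcal N$, regular outside $\operatorname{Supp}\Theta$. Define the open set
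$$X^0=\{x\notin\operatorname{Supp}\Theta:\ \sigma\text{ generates }\mathcal N\text{ at }x,\text{ and }D\text{ is Cartier at }x\}.$$

**Step 1. The set $H\cap X^0$ is exactly the locus where $s^k$ generates $\mathcal N|_H$.**

One inclusion is clear. Suppose $s^k$ generates at $x$. Then $x\notin\operatorname{Supp}\Theta$ and $\sigma$ generates at $x$. Near $x$, the divisor $D=N$ is $\mathbb Q$-Cartier and $s$ generates $\mathcal O_H(D|_H)$.

No lc centre of $(X,\Delta)$ lies in $H$, so $\mathcal O_X(D)|_H$ is $S_2$ near $x$ by (A). It agrees with $\mathcal O_H(D|_H)$ in codimension one, so the two sheaves are equal near $x$. By Nakayama's lemma, $D$ is Cartier at $x$.

In particular, if $X^0$ is empty then $s=0$ and there is nothing to prove.

**Step 2. A surjective restriction map.**

Apply Construction 2.1 to the pair $(X,H+\Delta)$, the divisor $N$ and the set $X^0$. Thus $K_Y+\Delta_Y=\pi^*(K+H+\Delta)$. Let $kA$ be the divisor of $\sigma$ as a rational section of $\pi^*\mathcal N$. It is supported in $F$ and need not be effective. Put
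$$\Gamma=\Delta_Y-R+\tfrac{q-1}{q}A-\pi^*N,\qquad M=-\lfloor\Gamma\rfloor .$$
Since $A\sim_{\mathbb Q}\pi^*N\sim_{\mathbb Q}q(K_Y+\Delta_Y)$, we have
$$M\sim_{\mathbb Q}K_Y+R+\{\Gamma\}.$$
On $Y\setminus F$ we have $A=0$, and $\pi^*N=\pi^*D$ is Cartier. So $\{\Gamma\}$ and $R$ have no common component, and
$$M=\pi^*D-\lfloor\Delta_Y-R\rfloor\ \ge\ \pi^*D\quad\text{on }Y\setminus F, \tag{3.1}$$
with equality at the generic points of $R$.

Let $T$ be the sum of the components of $R$ that lie in $\pi^{-1}(H)$. It is a reduced Cartier divisor. The divisor of $t$ on $Y$ is supported in $\Xi$ and has no component in common with $R-T$. Hence $t$ does not vanish identically on any stratum of $(Y,R-T)$.

By (D1), applied to $Y\to Z$, multiplication by $t$ is injective on $H^1(Y,\mathcal O_Y(M-T))$. On the other hand, $t$ annihilates $H^0(T,\mathcal O_T(M))$. So the connecting map between these groups is zero, and
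$$H^0(Y,\mathcal O_Y(M))\longrightarrow H^0(T,\mathcal O_T(M))\quad\text{is surjective.} \tag{3.2}$$

**Step 3. The section $s$ defines a section of $\mathcal O_T(M)$.**

On $H\cap X^0$, $s$ is a section of the line bundle $\mathcal O_X(D)|_H$. Pulling back by $T\to H$ and using (3.1), we get a section $s_T$ of $\mathcal O_T(M)$ over $T\setminus F$. Since $T$ is Cohen–Macaulay, it suffices to show that $s_T$ is regular at each generic point $\xi$ of $T\cap F$.

At $\xi$ the scheme $Y$ is smooth, and exactly two components of $\Xi$ pass through $\xi$, say $E\subset T$ and $E'\subset F$. The rational section $\sigma|_E$ of $\pi^*\mathcal N|_E$ has order $kA_{E'}$ at $\xi$. It is also the pull-back of the regular section $s^k$, which vanishes at $\pi(\xi)$ by Step 1. Therefore
$$A_{E'}>0 .$$
Under the identification of $\mathcal O_Y(kM)$ with $\pi^*\mathcal N$ at the generic point of $E$, we have $s_T^k=\sigma|_E$. Since $M\ge-\Gamma$ and $R_{E'}=0$,
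$$\operatorname{ord}_\xi s_T=A_{E'}+(M-\pi^*N)_{E'}\ \ge\ \tfrac1qA_{E'}-(\Delta_Y)_{E'}\ >\ -1 .$$
This order is an integer, so it is nonnegative.

**Step 4. Descent to $X$.**

By (3.2), choose $\varphi\in H^0(Y,\mathcal O_Y(M))$ restricting to $s_T$. Regard it as a rational function on $X$, equal to zero on the components that miss $X^0$.

Let $P$ be a prime divisor of $X$ in the closure of $X^0$, identified with its strict transform. The hypothesis on $\sigma$ gives $A_P\ge q(\Delta-\Phi)_P$, so
$$\Gamma_P+qK_P\ \ge\ (H+\Delta-R)_P+(q-1)(\Delta-\Phi)_P-q\Delta_P .$$
If $P\subset\operatorname{Supp}\Theta$, then $H_P=R_P=0$, and the right side equals $-(q-1)\Phi_P\ge-B'_P$. Otherwise $\Phi_P=\Delta_P$, and the right side is at least $-q\Delta_P=-B'_P$. In both cases $M_P\le(qK+B')_P$, so $\varphi$ has the allowed pole order along $P$.

Now let $P$ be a prime divisor on $Y$ that comes either from a branch of a node outside $X^0$, or from a component of $H$ that misses $X^0$. Then
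$$(\Delta_Y)_P=1,\qquad R_P=(\pi^*N)_P=0,\qquad A_P\ge0 .$$
Hence $M_P\le-1$, and $\varphi$ vanishes along $P$.

Thus at a node outside $X^0$, $\varphi$ lies in the maximal ideal of both branches, so it is regular there. It is also regular at the nodes of $X^0$. This proves $\varphi\in H^0(X,\mathcal O_X(qK+B'))$.

On a component of $H$ that misses $X^0$, we have $\varphi=0$, and $s=0$ by Step 1. The strict transform of any other component of $H$ lies in $T$, and there $\varphi=s$ by construction. So $\varphi|_H=s$. ∎

## 4. A lemma on convex sets

**Lemma 4.1.** *Let $m\ge2$ and $r\ge1$ be integers, let $b\in\mathbb Z_{>0}^r$, and put $\Omega=\{\beta\in\mathbb R^r:\beta\ge b/m\}$. Let $\mathcal U\subset\Omega\cap\mathbb Q^r$ be nonempty, closed under rational convex combinations, and closed under adding vectors of $\mathbb Q_{\ge0}^r$. Assume that for all integers $l\ge1$ and all $z\in\mathbb Z^r$ with $z\ge lb$,*
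$$\frac z{lm-1}\in\mathcal U\quad\Longrightarrow\quad\frac z{lm}\in\mathcal U. \tag{4.1}$$
*Then either $b/m\in\mathcal U$, or there are $n\in\mathbb N^r\setminus\{0\}$ and $c\in\mathbb Z$ such that*
$$n\cdot b<c\le m-1\qquad\text{and}\qquad n\cdot\beta\ge c/m\ \text{ for all }\beta\in\mathcal U .$$

*Proof.* The closure $C$ of $\mathcal U$ is convex and has nonempty interior.

Every rational point $\beta$ of $C$ lies in $\mathcal U$. To see this, write $\beta=z/(lm)$ with $z$ integral. Then $z/(lm-1)$ is strictly larger than $\beta$ in each coordinate. So it dominates a point of $\mathcal U$ and belongs to $\mathcal U$, and (4.1) applies. We may therefore assume $b/m\notin C$.

A supporting half-space of $C$ is *tangent* if it is the only supporting half-space at some boundary point. A closed convex set with nonempty interior is the intersection of its tangent half-spaces [Roc70, Theorem 18.8]. In our case they have the form
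$$n\cdot\beta\ge c/m,\qquad 0\ne n\in\mathbb R^r_{\ge0},\quad c\in\mathbb R .$$
Those that contain $b/m$ contain all of $\Omega$. Call the others *essential*; they satisfy $c>n\cdot b>0$. Then $C$ is the intersection of $\Omega$ with the essential half-spaces, and there is at least one of these.

Fix an essential half-space, tangent at $\beta_0$. The point $\beta_0$ is interior to $\Omega$, since otherwise a coordinate half-space defining $\Omega$ would be a second supporting half-space there. Define
$$\phi:\mathbb Z\times\mathbb Z^r\to\mathbb R,\qquad\phi(l,z)=n\cdot z-cl .$$

*Claim: $\phi$ takes no value in the interval $(-c/m,0)$.*

Suppose that $\phi(l',z')$ lies in this interval. By Dirichlet's approximation theorem, there are arbitrarily large integer multiples of $m\beta_0$ arbitrarily close to $\mathbb Z^r$. Adding $(l',z')$ to these approximations gives lattice points $(l_j,z_j)$ with
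$$l_j\to\infty,\qquad z_j-l_jm\beta_0\to z'-l'm\beta_0 .$$
Since $n\cdot\beta_0=c/m$, we have $\phi(l_j,z_j)\to\phi(l',z')<0$. So $z_j/(l_jm)\notin C$ for large $j$. Also $z_j\ge l_jb$ for large $j$, because $\beta_0$ is interior to $\Omega$. By (4.1) and the equality $\mathcal U=C\cap\mathbb Q^r$,
$$\gamma_j:=\frac{z_j}{l_jm-1}\notin C\qquad\text{for large }j.$$
Choose unit vectors $\nu_j$ with $\nu_j\cdot\gamma_j\le\nu_j\cdot\beta$ for all $\beta\in C$, and pass to a subsequence with $\nu_j\to\nu$. Since $\gamma_j\to\beta_0$, the vector $\nu$ defines a supporting half-space at $\beta_0$. Hence $\nu$ is a positive multiple of $n$.

Now $\nu_j\cdot(\gamma_j-\beta_0)\le0$, and
$$(l_jm-1)(\gamma_j-\beta_0)\to y:=z'-l'm\beta_0+\beta_0 .$$
Thus $n\cdot y\le0$. But $n\cdot y=\phi(l',z')+c/m>0$. This proves the claim.

By the claim, the image of $\phi$ is a nonzero subgroup of $\mathbb R$ that is not dense. Rescale $(n,c)$ so that the image is $\mathbb Z$. Then $n\in\mathbb N^r$ and $c\in\mathbb Z$. Since $-1$ is a value of $\phi$, the claim gives
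$$n\cdot b<c\le m .$$
As every $b_i\ge1$, there are only finitely many such pairs $(n,c)$. So $C$ is a rational polyhedron, and our half-space defines a facet of it.

It remains to exclude $c=m$. We may now take $\beta_0=z_0/(l_0m)$, with $l_0\ge1$ and $z_0$ integral, in the relative interior of that facet. Choose $(l',z')$ with $\phi(l',z')=-1$ and put
$$(l,z)=(l',z')+j(l_0,z_0).$$
Then $\phi(l,z)=-1$. If $c=m$, this says $n\cdot z=lm-1$. So $z/(lm-1)$ lies on the hyperplane $n\cdot\beta=1$ of the facet, and it tends to $\beta_0$ as $j\to\infty$.

For large $j$ it therefore lies in $\mathcal U$, and $z\ge lb$. By (4.1), $z/(lm)\in\mathcal U$. This contradicts $n\cdot z/(lm)<1$. ∎

## 5. The extension theorem

**Theorem 5.1.** *In Setting 3.1, let $\Delta=\sum a_iD_i$ with effective $\mathbb Z$-divisors $D_i$. Assume that $K+\Delta$ is ample over $Z$, that $m\ge1$, and that $(a,m,b)$ satisfies $(*)$. Put $D=mK+\sum b_iD_i$. Then*
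$$H^0(X,\mathcal O_X(D))\longrightarrow H^0(H,\mathcal O_H(D|_H))$$
*is surjective.*

*Proof.* **Step 1. Reductions.**

Only finitely many $n\in\mathbb N^r$ satisfy $n\cdot a\le1$. Consider the $a'\in[0,1]^r$ for which $(X,H+\sum a_i'D_i)$ is slc and $0\le n\cdot(ma'-b)\le1$ for all these $n$. They form a rational polytope containing $a$.

Take a rational point $a'$ of this polytope very close to $a$. Then all $a_i'>0$, ampleness is preserved, and $n\cdot a'\le1$ implies $n\cdot a\le1$. So $(a',m,b)$ satisfies $(*)$. Since $D$ has not changed, we may assume that $a$ is rational.

Next, let $P$ be a prime component of $\Delta$, and let $\mu_P\in\mathbb N^r$ list its multiplicities in the $D_i$. Its coefficients in $\Delta$ and $\sum b_iD_i$ are $\mu_P\cdot a$ and $\mu_P\cdot b$. These coefficients again satisfy $(*)$, as one sees by taking $n=\sum n_P\mu_P$. So we may assume that the $D_i$ are distinct prime divisors.

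**Step 2. A consequence of $(*)$.**

Unit vectors give $0\le\theta_i\le1$. Hence $b_i=ma_i-\theta_i>-1$, so $b_i\ge0$. We claim that
$$n\in\mathbb N^r,\quad n\cdot a>1\quad\Longrightarrow\quad n\cdot b\ge m-1. \tag{5.1}$$
Since $b\ge0$, it suffices to treat a minimal such $n$. Then $n$ is the sum of a unit vector and some $n'\in\mathbb N^r$ with $n'\cdot a\le1$. So $n\cdot\theta\le2$, and
$$n\cdot b=m(n\cdot a)-n\cdot\theta>m-2 .$$
This proves (5.1). Applied to large multiples of unit vectors, it shows that all $b_i\ge1$ when $m\ge2$.

**Step 3. The set of pole orders.**

Let $\Delta^0$ be the part of $\Delta$ where $\theta_i=0$, so that $m\Delta^0$ is integral. From now on, index vectors only by those $i$ with $\theta_i>0$. Conditions $(*)$ and (5.1) remain valid. Put
$$\Delta_\beta=\Delta^0+\sum\beta_iD_i .$$
Thus $\Delta=\Delta_a$ and $D=m(K+\Delta_{b/m})$.

Fix $s\in H^0(H,\mathcal O_H(D|_H))$ and define
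$$\mathcal U=\{\text{rational }\beta\ge b/m:\ s^k\text{ lifts to }km(K+\Delta_\beta)\text{ for some }k\ge1\}.$$
Taking powers and products of lifts shows that $\mathcal U$ is closed under rational convex combinations and under adding nonnegative rational vectors.

Choose $k$ such that $km(K+\Delta)$ is Cartier, and let $\mathcal N$ be the corresponding ample line bundle. Let $I$ be the ideal of $\bigcup_{\theta_i>0}D_i$. The section $s^k$ of $\mathcal N|_H$ vanishes on the zero set of $I\mathcal O_H$. So for $h\gg0$, $s^{kh}$ is a section of $I\mathcal O_H\otimes\mathcal N^h$. By Serre vanishing, it lifts to a section of $I\otimes\mathcal N^h$ for $h\gg0$. Therefore
$$a-(\varepsilon,\dots,\varepsilon)\in\mathcal U\quad\text{for some }\varepsilon>0. \tag{5.2}$$

Apply Proposition 3.2 to $s^l$, with $q=lm$, $B=lm\Delta_{b/m}$, $\Phi=\Delta_\beta$ and $B'=lm\Delta_{z/(lm)}$. For integral $z$ and $l\ge1$ it gives
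$$\beta\in\mathcal U,\quad z\ge(lm-1)\beta\quad\Longrightarrow\quad s^l\text{ lifts to }lm(K+\Delta_{z/(lm)}). \tag{5.3}$$

**Step 4. Conclusion.**

By (5.3) with $l=1$ and $z=b$, it suffices to find $\beta\in\mathcal U$ with $b\ge(m-1)\beta$. If $m=1$, or if the index set is empty, any element of $\mathcal U$ will do.

Otherwise Lemma 4.1 applies, since (5.3) implies (4.1). Suppose its second alternative holds. By (5.2),
$$m(n\cdot a)>c\ge n\cdot b+1 ,$$
so $n\cdot\theta>1$. Then $n\cdot a>1$ by $(*)$, and $n\cdot b\ge m-1$ by (5.1). This contradicts $n\cdot b<c\le m-1$.

Hence $b/m\in\mathcal U$, and we take $\beta=b/m$. ∎

**Corollary 5.2.** *In Setting 3.1, let $\Delta=\sum a_iD_i$, let $m\in\mathbb Z$, and assume $(*)$. Put $D=mK+\sum b_iD_i$. Then $\mathcal O_X(D)|_H\to\mathcal O_H(D|_H)$ is an isomorphism. Equivalently, $\mathcal O_X(D)$ is $S_3$ along $H$.*

*Proof.* The map is injective because $\mathcal O_X(D)$ is $S_2$. Surjectivity is local, so take $X=Z$ affine. Ampleness is then automatic.

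As in Step 1 above, we may assume that $a$ is rational. Choose $q>0$ such that $qa$ is integral, $q(K+\Delta)$ is Cartier, and $m+q\ge1$. Replacing $(m,b)$ by $(m+q,b+qa)$ leaves $\theta$ unchanged and twists the map by a line bundle. Now apply Theorem 5.1. ∎

This contains [K1, Proposition 5] and [K2, Proposition 3].

## 6. Proof of Theorem 1, parts (1) and (2)

Write $\mathcal F=\mathcal F_{m,b}$. Given (1), Grauert's theorem reduces (2) to showing that $h^0$ of the fibres of $\mathcal F$ is locally constant.

**Smooth complex bases.** Let $t_1,\dots,t_d$ be local coordinates at a closed point of $S$. Put $X_i=(t_1=\dots=t_i=0)$, and let $\mathcal F_i$ be the sheaf $\mathcal F_{m,b}$ of the restricted family $X_i$.

By (E), the pair $(X_i,X_{i+1}+\Delta|_{X_i})$ is slc. The function $t_{i+1}$ is a non-zero-divisor on $\mathcal F_i$. Corollary 5.2, applied on affine open sets, gives
$$\mathcal F_i/t_{i+1}\mathcal F_i=\mathcal F_{i+1}.$$
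So $t_1,\dots,t_d$ is an $\mathcal F$-regular sequence with quotient $\mathcal F_d$. Thus $\mathcal F$ is flat, with $S_2$ fibres of full support. Such a sheaf is the push-forward of its restriction to $V$, and remains so after any base change [HK04, §3]. This proves (1).

Suppose that $f$ is stable, and pull it back to a smooth curve. Near any closed point of the curve, Theorem 5.1 shows that all sections on the fibre extend. So $h^0$ at that point equals its generic value on the curve. It follows that $h^0$ is locally constant on $S$, which proves (2).

**Discrete valuation rings.** A locally stable, or stable, family over a DVR $\Lambda\supset\mathbb Q$ descends to a family of the same kind over a finitely generated $\mathbb Q$-subalgebra $\Lambda_0\subset\Lambda$. This is the usual limit argument. Flatness, the $\mathbb R$-Cartier condition and ampleness descend. The conditions on the fibres are constructible, so they hold everywhere after enlarging $\Lambda_0$.

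Let $S'\to\operatorname{Spec}\Lambda_0$ be a resolution. The dominant map $\operatorname{Spec}\Lambda\to\operatorname{Spec}\Lambda_0$ lifts to $S'$ by the valuative criterion of properness. Statements (1) and (2) hold over $S'$, since they can be checked after the field extension $\mathbb Q\subset\mathbb C$. By base change they hold over $\Lambda$.

**Reduced bases.** Statement (1) now follows from (F). For (2), the function $h^0$ is upper semicontinuous. Every specialization in $S$ is realized by a DVR, so $h^0$ is also constant under specialization. Hence it is locally constant. ∎

## 7. Proof of the converse

Let $Q$ be a smooth quadric of dimension $d\ge1$, let $L=\mathcal O_Q(1)$, and let $p\ge1$. Let $\rho:Y\to Q$ be the total space of $L^{-p}\oplus L^{-1}$, with tautological sections $u$ of $\rho^*L^{-p}$ and $v$ of $\rho^*L^{-1}$. Writing $L$ also for its pull-back, we have
$$K_Y\sim(p+1-d)L .$$
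The morphism $Y\to X:=\operatorname{Spec}H^0(Y,\mathcal O_Y)$ contracts the zero section $Q$ to a point $x$ and is an isomorphism elsewhere. The zero section has codimension 2, so we identify divisors on $X$ and $Y$.

Let $D\sim eL$ with $e\ge0$. For the projection $Y\setminus Q\to Q$, the direct images of the structure sheaf are $\bigoplus_{i,j\ge0}L^{pi+j}$ in degree 0 and $\bigoplus_{i,j\ge1}L^{-pi-j}$ in degree 1. Nonnegative powers of $L$ have no higher cohomology. Hence
$$H^2_x(X,\mathcal O_X(D))=H^1(Y\setminus Q,L^e)=\bigoplus_{i,j\ge1}H^0(Q,L^{e-pi-j}).$$
In particular,
$$e\ge p+1\quad\Longrightarrow\quad\operatorname{depth}_x\mathcal O_X(D)=2. \tag{7.1}$$

Choose a general $\psi\in H^0(Q,L)$. Then $t=v\psi$ is a regular function on $X$, and $H=(t=0)$ is a reduced snc divisor on $Y$.

Suppose that $a$ is rational and $(*)$ fails. We choose $p$, $d$ and the $D_i$ so that $K_Y+\Delta\sim_{\mathbb Q}0$, the pair $(Y,H+\Delta)$ is lc, and $D=mK+\sum b_iD_i$ has $e\ge p+1$.

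*Case 1: there is $n\in\mathbb N^r$ with $n\cdot a\le1$ and $n\cdot\theta>1$.* Choose $p$ with $pa$ integral, and put $d=p(1-n\cdot a)+1$. Then $K_Y\sim p(n\cdot a)L$.

For $c\in\mathbb C$ let $G_c=(u=cv^p)\sim-pL$. Let $D_i$ be the sum of $n_i$ of the $G_c$, using distinct values of $c$ throughout. Then $K_Y+\Delta\sim_{\mathbb Q}0$. Each $H+G_c$ is snc, and $\Delta$ is a convex combination of $0$ and the $G_c$. So $(Y,H+\Delta)$ is lc. Finally, $e=p(n\cdot\theta)$ is an integer larger than $p$.

*Case 2: some $\theta_i<0$.* Choose $q>0$ with $qa_i$ integral and $-q\theta_i\ge2$. Put $p=1$ and $d=qa_i+2$. Let $D_i$ be the pull-back of a general member of $|qL|$, and let the other $D_j$ be empty. Then $K_Y+\Delta\sim_{\mathbb Q}0$, the divisor $H+D_i$ is snc, and $e=-q\theta_i\ge2$.

In both cases $K_X+\Delta\sim_{\mathbb Q}0$ and $(X,H+\Delta)$ is lc. By (E) and Bertini's theorem, $t:(X,\Delta)\to\mathbb A^1$ is locally stable over a neighbourhood of $0$. By (7.1), $\mathcal O_X(D)|_H$ has depth 1 at $x$, while $\dim H\ge2$. So it is not $S_2$, and $\mathcal F_{m,b}$ does not commute with base change. This completes the proof of Theorem 1. ∎

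**Remark.** The construction also answers two other questions of [K1] negatively.

- Question 10 asks whether $\omega_X^{[m+1]}(\lceil m\Delta\rceil)$ is $S_3$ along $H$ when the coefficients are $\ge\frac12$. For weight $\frac35$ and $m=2$, this sheaf has $\theta=-\frac15$. Case 2 gives a counterexample.
- Question 9 asks whether, for coefficients $\ge\frac23$, the sheaf $\omega_X^{[m]}(\lfloor m\Delta\rfloor)$ has depth $\ge3$ at every point of codimension $\ge3$ that is not an lc centre. Replace $(Q,L)$ by $(\mathbb P^1,\mathcal O(1))$ and take $p=2$, so that $K_Y\sim L$. Let $\Delta=\frac7{10}(G_0+G_1)+F_1+\frac45F_2$, where $F_1,F_2$ are distinct fibres of $\rho$. Then $K_Y+\Delta\sim_{\mathbb Q}0$. A tacnode has lc threshold $\frac34$, so the pair is plt and $x$ is not an lc centre. But $4K+\lfloor4\Delta\rfloor\sim3L$, so the depth at $x$ is 2 by (7.1).

## 8. Proof of Theorem 3

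We may work over $\mathbb C$. Consider the pairs $(\Delta',\Theta')$ supported in $\operatorname{Supp}\Delta$ such that $(X,\Delta')$ is slc, $0\le\Theta'\le\Delta'$, and $D+\Theta'$ is $\mathbb R$-Cartier. They form a rational polytope, and ampleness is an open condition. So we may assume that $\Delta$ and $\Theta$ are rational.

The sheaf $\mathcal O_X(D)$ is a direct summand of the push-forward of the corresponding sheaf on the double cover (B). So we may also assume that the components of $X$ are smooth in codimension one.

Put $N=D+\Theta$, and let $X^0$ be the set of points outside $\operatorname{Supp}\Theta$ where $D$ is Cartier. It contains all generic points and nodes. Apply Construction 2.1 and put
$$\Gamma=\Delta_Y-R-\pi^*N,\qquad M=-\lfloor\Gamma\rfloor .$$
Since $\pi^*N$ is integral outside $F$, the divisor $R+\{\Gamma\}$ is a boundary. Moreover,
$$M-(K_Y+R+\{\Gamma\})\sim_{\mathbb Q}\pi^*(N-K_X-\Delta).$$
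By (D2), it suffices to show that $\pi_*\mathcal O_Y(M)=\mathcal O_X(D)$.

For a prime divisor $P$ on $X$, we have $0\le(\Delta-\Theta)_P\le1$, and the value 1 occurs exactly when $R_P=1$. So $M_P=D_P$. Since $\pi$ is an isomorphism over the nodes, $\pi_*\mathcal O_Y(M)\subset\mathcal O_X(D)$.

Conversely, let $\varphi$ be a local section of $\mathcal O_X(D)$, and let $kN$ be Cartier. Then $\varphi^k$ is a section of $\mathcal O_X(kN)$. If it generates at a point, then $(\operatorname{div}\varphi+D)+\Theta=0$ nearby. Both summands are effective, so both vanish, and the point lies in $X^0$. Hence, for every prime divisor $E$ on $Y$,
$$\operatorname{ord}_E\varphi+(\pi^*N)_E\ge0,\quad\text{with strict inequality if }E\subset F .$$
Also $(\Delta_Y-R)_E\le1$, with strict inequality if $E\not\subset F$. Since $M\ge-\Gamma$, these inequalities give $\operatorname{ord}_E\varphi+M_E>-1$. So $\varphi$ is a section of $\mathcal O_Y(M)$, as required.

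For the last assertion, take $D=mK_X+\lfloor m\Delta\rfloor$ and $\Theta=\{m\Delta\}$. The assumption on the coefficients gives $\Theta\le\Delta$, and $D+\Theta-(K_X+\Delta)=(m-1)(K_X+\Delta)$ is ample. ∎
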